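# Lifting for arbitrary gadgets: discrepancy, information, and a counterexample

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove deterministic and randomized query-to-communication lifting for every gadget whose discrepancy is polynomially small under *some* distribution. Earlier discrepancy-based theorems required a product distribution. Our simulation is exact, and its depth has an exponential tail.

We also settle the information-lifting conjecture of Chattopadhyay, Filmus, Koroth, Meir and Pitassi. It holds for all search problems of linear query complexity, but it is false in general, even for total gadgets. For a problem of query complexity $d$ on $n$ bits, the optimal multiplier of the gadget's information complexity is $d^2/n$. The multiplier $d$ is recovered for a linearized version of information complexity.

## 1. Introduction

Let $S\subseteq\{0,1\}^n\times\mathcal O$ be a search problem, with $n\ge2$. A *gadget* is a nonconstant, possibly partial, Boolean function $g$ on a finite set $\mathcal X\times\mathcal Y$. Logarithms are base 2, and $K$ denotes absolute constants.

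We write $D^{dt},R^{dt}_\varepsilon,D^{cc},R^{cc}_\varepsilon$ for the usual query and public-coin communication complexities. We write $\bar R^{dt}_\varepsilon$ for worst-case *expected* query complexity. By Markov's inequality, $\bar R^{dt}_\varepsilon\ge\eta R^{dt}_{\varepsilon+\eta}$.

For a distribution $\mu$ on the domain of $g$, let
$$\mathrm{disc}_\mu(g)=\max_{A\times B}\Big|\sum_{(x,y)\in A\times B}\mu(x,y)(-1)^{g(x,y)}\Big|,\qquad \Delta(g)=\max_\mu\log\frac1{\mathrm{disc}_\mu(g)}.$$
For a protocol $\pi$ with transcript $\Pi$ (including public coins), let
$$\mathrm{IC}_\mu(\pi)=I(\Pi;X\mid Y)+I(\Pi;Y\mid X),\qquad \mathrm{adv}_\mu(\pi)=\Pr[\text{correct}]-\Pr[\text{wrong}].$$
The information complexity $\mathrm{IC}(g)$ is the infimum of $\max_\mu \mathrm{IC}_\mu(\pi)$ over protocols with error at most $1/3$ on every input.

### Previous results

Chattopadhyay, Filmus, Koroth, Meir and Pitassi [1] proved lifting for $b$-bit gadgets with $b\ge c\log n$ and discrepancy $2^{-\Omega(b)}$ under the uniform distribution. The strongest extension is due to Manor and Meir [2]. If $g$ has discrepancy $2^{-\Delta}\le n^{-c}$ under a **product** distribution, they prove
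$$D^{cc}(S\circ g^n)=\Omega(\Delta\, D^{dt}(S)),\qquad R^{cc}_\varepsilon(S\circ g^n)=\Omega\big(\Delta\,(R^{dt}_{\varepsilon+2^{-\Delta/50}}(S)-O(1))\big).$$

The paper [1] asks for lifting under non-product distributions, for a direct-product version, and for lifting with the disjointness gadget. Its main question is the following.

**Conjecture** ([1, Conjecture 1.4]). If $g$ is total and $\mathrm{IC}(g)\ge c\log n$, then $R^{cc}_\varepsilon(S\circ g^n)=\Omega(R^{dt}_{\varepsilon'}(S)\cdot \mathrm{IC}(g))$.

For arbitrary gadgets, such bounds were known for particular outer problems, including direct sum [3] and gap majority [4]. Sawettamalya [5] recently proved bounds for symmetric outer functions and in terms of total influence, and lists the general question as open. Lifting was known to fail for the *partial* Gap-Hamming gadget [6, 7], which the conjecture does not cover.

### New results

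A *matched pair* consists of distributions $\mu_b$ on $g^{-1}(b)$, for $b=0,1$, with the same marginal $\nu$ on $\mathcal Y$. For $z\in\{0,1\}^n$ put $\mu_z=\mu_{z_1}\times\dots\times\mu_{z_n}$.

**Theorem 1.** There is a constant $c$ such that every $g$ with $\Delta=\Delta(g)\ge c\log n$ has a matched pair with the following property. For every protocol on $\mathcal X^n\times\mathcal Y^n$ of cost $C$, there is a random decision tree $\mathcal T$ whose output on each $z$ is distributed exactly as the transcript on $\mu_z$, and
$$\mathbb E\,2^{\Delta\cdot\mathrm{depth}(\mathcal T)/4}\le2^{C+1}.$$
Consequently, for every $S$ and all $\varepsilon\ge0$, $\eta>0$,
$$D^{cc}(S\circ g^n)\ge\tfrac\Delta4D^{dt}(S)-1,\qquad R^{cc}_\varepsilon(S\circ g^n)\ge\tfrac\Delta4R^{dt}_{\varepsilon+\eta}(S)-\log\tfrac2\eta .$$

This implies the main theorems of [1] and [2]. It covers many more gadgets, since product discrepancy can be constant while general discrepancy is exponentially small [8].

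It also gives a direct-product form of lifting. If randomized trees of depth $k$ cannot guarantee success probability above $s$, then protocols of cost $\Delta k/8$ cannot guarantee success above $s+2^{1-\Delta k/8}$.

Next, by analogy with linearized query complexity [9], define
$$L(g)=\sup_\mu\ \inf_{\pi:\ \mathrm{adv}_\mu(\pi)>0}\ \frac{\mathrm{IC}_\mu(\pi)+1}{\mathrm{adv}_\mu(\pi)}.$$

**Theorem 2.** For any $g$, $S$ and $\varepsilon$, let $d=\bar R^{dt}_\varepsilon(S)$ and $C=R^{cc}_\varepsilon(S\circ g^n)$. Then:

- **(a)** $C+n+d\log n=\Omega(d\cdot L(g))$.
- **(b)** $C+n+d\log n=\Omega\big(\frac{d^2}{n}\cdot \mathrm{IC}(g)\big)$.

By (b), the conjecture holds for every $S$ with $d\ge\delta n$, with constants depending on $\delta$. We also show that $k$-bit disjointness has $L=\Omega(k)$. So (a) gives $C=\Omega(kd)$ for this gadget whenever $k\ge c\max(\log n,n/d)$.

**Theorem 3.** For every sufficiently large odd $m$, there are **total** gadgets $g$, with $\mathrm{IC}(g)$ arbitrarily large, that have a protocol of cost $O(\mathrm{IC}(g)/m)$ and advantage $\Omega(m^{-1/2})$ on every input.

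Consequently, for fixed $\varepsilon,\varepsilon'\in(0,1)$ and every $n\ge c_{\varepsilon,\varepsilon'}m$, there is an $S$ such that all these gadgets satisfy
$$R^{dt}_{\varepsilon'}(S)=\Theta(n/\sqrt m),\qquad R^{cc}_\varepsilon(S\circ g^n)=O(n\cdot\mathrm{IC}(g)/m).$$

Thus the conjecture fails by a factor as large as $\Omega(\sqrt n)$. The multiplier $d^2/n$ in Theorem 2(b) is optimal for $d$ ranging from order $\sqrt n$ to $n$. The counterexample persists if $\mathrm{IC}$ is defined with smaller or zero error.

We do not remove the logarithmic threshold on the gadget. We also do not know whether the additive $n$ in Theorem 2(a) is necessary.

**Method.** The simulations in [1, 2] proceed round by round and maintain a dense rectangle. We instead transform the entire protocol one *coordinate* at a time. Theorems 1 and 2 are two analyses of this transformation.

## 2. Eliminating one coordinate

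Fix a matched pair. In a *level-$k$ hybrid*, Alice holds $x_{>k}$, Bob holds $y_{>k}$, and the bits $z_1,\dots,z_k$ may be queried publicly. Formally, a hybrid is a finite tree with four kinds of internal nodes: randomized messages of Alice, randomized messages of Bob, public coins, and queries.

The probability of reaching a node $v$ factors as
$$c_v\,e_v(z)\,f_v(x_{>k})\,h_v(y_{>k}).$$
Here $c_v$, $f_v$ and $h_v$ are the products of the transition probabilities of the coins, Alice and Bob respectively. The factor $e_v(z)\in\{0,1\}$ indicates consistency with the queries.

Let $\Pi_0$ be a protocol of cost $C$, written as a public coin followed by a deterministic protocol. We build a level-$i$ hybrid $\Pi_i$ from $\Pi_{i-1}$. The idea of postponing a query while the two possible behaviours can be coupled comes from query composition theorems [6, 9].

The hybrid $\Pi_i$ first samples $y\sim\nu$ publicly. For this $y$ and each node $v$ of $\Pi_{i-1}$, define functions of $x_{>i}$ by
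$$F^b_v=\mathbb E_{x\sim\mu_b(\cdot\mid y)}f_v(x,\cdot),\qquad U_v=\min(F_v^0,F_v^1),\qquad W^b_v=F^b_v-U_v.$$
At an Alice node $v$ with children $w$, we have $F_v^b=\sum_wF_w^b$. Therefore
$$R_v:=U_v-\sum_wU_w\ge0,\qquad \sum_wW^b_w=W^b_v+R_v.$$

Now $\Pi_i$ follows $\Pi_{i-1}$, with Bob using $y_i=y$. Only Alice's nodes change.

- **Before $z_i$ is queried,** Alice sends $w$ with probability $U_w/U_v$ and sends "query" with probability $R_v/U_v$. In the second case $z_i$ is queried and she speaks again at $v$.
- **Once the answer $z_i=b$ is known,** she sends $w$ with probability $W^b_w/(W^b_v+R_v)$.

If a denominator vanishes, she acts arbitrarily.

Each elimination adds at most one message to a path and one symbol to an alphabet. So every hybrid sends at most $T:=C+n$ messages, from alphabets of size at most $n+2$.

A leaf of $\Pi_i$ is a triple $(y,\ell,\tau)$, where $\ell$ is a leaf of $\Pi_{i-1}$. Either $\tau=\bot$, meaning that $z_i$ was not queried, or $\tau=(t,b)\in[T]\times\{0,1\}$ records the position and answer of the query.

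**Lemma 4.** Alice's factor at $(y,\ell,\bot)$ is $U_\ell$. Her factors $W_\ell^{t,b}$ at the other leaves satisfy $\sum_tW_\ell^{t,b}=W_\ell^b$. Hence, for every $z$ and all remaining inputs, $(y,\ell)$ is distributed as in $\Pi_{i-1}$ with $(x_i,y_i)\sim\mu_{z_i}$.

*Proof.* We prove the two identities for all nodes, by induction down the tree. At the root, $U=1$ and $W^b=0$.

At an Alice node $v$, the unqueried weight $U_v$ passes $U_w$ to the child $w$. The weight with answer $b$ is $W_v^b$ from earlier queries plus $R_v$ from a query at $v$. It passes $W_w^b$ to $w$. Other nodes do not change Alice's factors.

The last claim follows from $U_\ell+W_\ell^{z_i}=F_\ell^{z_i}$. ∎

The hybrid $\Pi_n$ has no inputs other than $z$. Sampling an outgoing edge in advance at every non-query node gives a random decision tree $\mathcal T$. By Lemma 4, it samples the transcript of $\Pi_0$ on $\mu_z$ exactly. It remains to bound its queries.

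## 3. Proof of Theorem 1

We use the factorization form of Grothendieck's inequality [10]. For every real matrix $A$, there are probability vectors $\alpha',\nu'$ such that, for all $f,h$,
$$|f^{\mathsf T}Ah|\le2\,\|A\|_{\infty\to1}\,\|f\|_{L^2(\alpha')}\|h\|_{L^2(\nu')}.$$

**Lemma 5.** Suppose $\mathrm{disc}_\mu(g)\le\theta^2$, where $\theta\le1/10$. Then there are a matched pair and a distribution $\alpha$ on $\mathcal X$ such that the operators $(E_bf)(y)=\mathbb E_{\mu_b}[f(X)\mid y]$, from $L^2(\alpha)$ to $L^2(\nu)$, satisfy
$$\|(E_0+E_1)/2\|\le1+K\theta,\qquad\|E_0-E_1\|\le K\theta.$$

*Proof.* The matrix $A=\mu\cdot(-1)^g$ has $\|A\|_{\infty\to1}\le4\theta^2$. Take $\alpha',\nu'$ as above. Let $m_b(y)=\Pr_\mu[Y=y,\ g=b]$ and $m=m_0+m_1$. The discrepancy bound gives $\sum_y|m_0-m_1|\le2\theta^2$.

Call $y$ *good* if $m(y)>0$, $|m_0(y)-m_1(y)|\le\theta m(y)$, and $\nu'(y)\le m(y)/\theta$. The other values have $m$-mass at most $2\theta+\theta$.

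Let $\nu$ be $m$ conditioned on being good. With $\mu_X$ the marginal of $\mu$ on $\mathcal X$, put
$$\mu_b(x,y)=\nu(y)\,\mu(x\mid y,\ g=b),\qquad \alpha=(1-\theta)\mu_X+\theta\alpha'.$$

Let $Pf(y)=\mathbb E_\mu[f\mid y]$ and $Gf(y)=\mathbb E_\mu[(-1)^gf\mid y]$. Jensen's inequality gives $\|P\|\le((1-\theta)(1-3\theta))^{-1/2}$. Since $\alpha'\le\alpha/\theta$, and $\nu'\le\nu/\theta$ on good values, we get $\|G\|\le8\theta/(1-3\theta)$.

Finally, $E_b=\frac{m}{2m_b}(P+(-1)^bG)$, and $m/(2m_b)=1\pm O(\theta)$ on good values. Both bounds follow. ∎

Apply Lemma 5 with $\theta=2^{-\Delta/2}$, and put $\lambda=2^{\Delta/4}$. If $C\ge n\Delta$, the tree that queries every bit proves the theorem. So assume $C<n\Delta$.

Let $q(\ell)$ be the number of queries on the path to $\ell$. Define
$$\Phi_k=\sum_{\ell\text{ leaf of }\Pi_k}c_\ell\,\lambda^{q(\ell)}\,\|f_\ell\|\,\|h_\ell\|,$$
with norms in $L^2(\alpha^{n-k})$ and $L^2(\nu^{n-k})$. Clearly $\Phi_0\le2^C$.

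The leaves of $\Pi_i$ arising from a leaf $\ell$ of $\Pi_{i-1}$ contribute
$$c_\ell\lambda^{q(\ell)}\,\mathbb E_{y\sim\nu}\Big[\|h_\ell(y,\cdot)\|\Big(\|U_\ell\|+\lambda\sum_{t,b}\|W^{t,b}_\ell\|\Big)\Big].$$
Pointwise, $0\le U_\ell\le(F^0_\ell+F^1_\ell)/2$ and $0\le W^{t,b}_\ell\le|F^0_\ell-F^1_\ell|$. Apply Cauchy–Schwarz in $y$, and then Lemma 5 for each fixed $x_{>i}$. This gives
$$\Phi_i\le(1+K\theta+2T\lambda K\theta)\,\Phi_{i-1}.$$
We have $T\le n(\Delta+1)$ and $\lambda\theta=2^{-\Delta/4}$. So the multiplier is at most $1+1/(2n)$ when $c$ is large, and $\Phi_n\le2^{C+1}$.

At level $n$, the number $c_\ell f_\ell h_\ell$ is the probability that $\ell$ is a leaf of $\mathcal T$. Therefore
$$\mathbb E\,\lambda^{\mathrm{depth}(\mathcal T)}\le\mathbb E\sum_{\ell\in\mathcal T}\lambda^{q(\ell)}=\Phi_n\le2^{C+1}.$$

If the protocol never errs, every tree in the support solves $S$, and one of them has depth at most $4(C+1)/\Delta$. In the randomized case, the depth exceeds $4(C+\log(2/\eta))/\Delta$ with probability at most $\eta$. Replace those trees by a single leaf. ∎

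## 4. Proof of Theorem 2

We use three standard facts. Public randomness may be continuous, in which case sums over transcripts are integrals.

- **(F1)** $\mathrm{IC}_\mu(\pi)$ is continuous and concave in $\mu$, is affine under public mixing of protocols, and is at most the communication cost.
- **(F2)** $\mathrm{IC}_\mu(\pi)$ is the expected sum, over messages, of $\mathrm{KL}(p\,\|\,q)$. Here $p$ is the law of the message given the history and the sender's input, and $q$ is its law given the history and the receiver's input. Replacing $q$ by any *predictor* computed from the history and the receiver's input gives an upper bound.
- **(F3)** If for every $\mu$ some $\pi$ satisfies $A\cdot\mathrm{adv}_\mu(\pi)-\mathrm{IC}_\mu(\pi)>B$, then one $\pi$ satisfies this for all $\mu$.

To see (F3), use compactness to reduce to finitely many protocols, and then apply the minimax theorem using (F1).

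Assume $d>0$ and put
$$\rho=\frac{C+n}{d}+\log n.$$
Then $\rho\ge n/d$. Since $d\le n$, also $\rho\ge\log T$. Both parts of the theorem follow from the next statement.

**Proposition 6.** For every $\mu$ there is a protocol $\pi$ for $g$ with $\mathrm{adv}_\mu(\pi)\ge d/(16n)$ and $\mathrm{IC}_\mu(\pi)+1\le K\rho\cdot\mathrm{adv}_\mu(\pi)$.

For a matched pair, let $\mathrm{tv}(\pi)$ be the total variation distance between the laws of $(Y,\text{transcript})$ under $\mu_0$ and $\mu_1$.

### 4.1 Charging queries to information

**Lemma 7.** For every matched pair there are a bit $b$ and a protocol $\pi$, of cost at most $T\lceil\log(n+2)\rceil$, such that $\mathrm{tv}(\pi)\ge d/(2n)$ and $\mathrm{IC}_{\mu_b}(\pi)\le8\rho\cdot\mathrm{tv}(\pi)$.

*Proof.* Apply Section 2 to an optimal protocol for $S\circ g^n$. The resulting tree has error at most $\varepsilon$, so on some $z$ it makes $p\ge d$ queries in expectation. Fix this $z$. Each hybrid is now an ordinary protocol.

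Let $J_k$ be the information cost of $\Pi_k$ under $\mu_{z_{k+1}}\times\dots\times\mu_{z_n}$, so $J_0\le C$. Let $p_i$ be the probability that $\Pi_i$ queries $z_i$. Later eliminations preserve this probability, so $\sum_ip_i=p$.

Fix $i$. Write $X=X_i$, $Y=Y_i$, $A=X_{>i}$ and $B=Y_{>i}$, and let $\Pi$ be the transcript of $\Pi_{i-1}$. Following the embedding of [3], define a protocol $\pi_i$ on input $(X,Y)$. The players sample $A$ publicly, Bob privately samples $B$ given $A$, and they run $\Pi_{i-1}$. This protocol does not use $z_i$.

By Lemma 4,
$$\mathrm{tv}(\pi_i)=\mathbb E_{Y,A,B}\sum_\ell c_\ell\, e_\ell(z)\,h_\ell(Y,B)\,\big(F^{z_i}_\ell(A)-F^{1-z_i}_\ell(A)\big)_+=p_i. \tag{1}$$

The chain rule and $I(X;B\mid YA)=0$ give
$$\begin{aligned}J_{i-1}&=I(\Pi;X\mid YAB)+I(\Pi;Y\mid XA)+I(\Pi;A\mid YB)+I(\Pi;B\mid XYA)\\&\ge \mathrm{IC}_{\mu_{z_i}}(\pi_i)+I(\Pi;A\mid YB)+I(\Pi;B\mid YA).\end{aligned}$$

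The transcript of $\Pi_i$ is $(Y,\Pi,\tau)$. The joint law of $(Y,\Pi,A,B)$ is unchanged, and $Y$ is independent of $(A,B)$. Hence
$$J_i\le I(\Pi;A\mid YB)+I(\Pi;B\mid YA)+2H(\tau),\qquad H(\tau)\le1+p_i\log T.$$
Telescoping yields
$$\sum_i\mathrm{IC}_{\mu_{z_i}}(\pi_i)\le C+2n+2p\log T\le4\rho p. \tag{2}$$

Choose $b$ with $\sum_{i:z_i=b}p_i\ge p/2$. The protocol $\pi$ publicly picks a uniform $i$. It runs $\pi_i$ if $z_i=b$, and otherwise does nothing. By (1), $\mathrm{tv}(\pi)\ge p/(2n)$. By (2), $\mathrm{IC}_{\mu_b}(\pi)\le4\rho p/n$. ∎

### 4.2 Controlling information under both distributions

Lemma 7 bounds the information under only one of $\mu_0,\mu_1$. We remedy this with a variant of the Braverman–Weinstein odometer [11], which was used for a similar purpose in [12].

**Lemma 8.** Let $\pi$ have cost at most $t$, where $t\geq2$, and let $\gamma=\mathrm{tv}(\pi)$. Suppose $r\ge\max(\log t,1/\gamma)$ and $\mathrm{IC}_{\mu_b}(\pi)\le r\gamma$. Then some $\pi'$ has $\gamma':=\mathrm{tv}(\pi')\ge\gamma/2$ and $\mathrm{IC}_{\bar\mu}(\pi')=O(r\gamma')$, where $\bar\mu=(\mu_0+\mu_1)/2$.

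*Proof.* Put $N=(t+4)^2$ and $\Lambda=\log N=O(r)$.

*Smoothing.* Before sending each bit, its sender sends $O(\Lambda)$ independent copies of it, each flipped with probability $1/3$. Use enough copies that their majority is wrong with probability at most $1/N$. The new transcript contains the old one and is a randomized function of it. So $\mathrm{tv}$ and the information cost are unchanged.

For each noisy bit, let $p$ be its probability of being 1 given the sender's input and the history. Let $q$ be the corresponding probability for the receiver under $\mu_b$, or $1/2$ if this is undefined. Both lie in $[1/3,2/3]$. Put $\delta=|p-q|$. By (F2) and Pinsker's inequality, $\mathbb E_{\mu_b}\sum\delta^2\le r\gamma$.

*Tests.* Before each noisy bit, with public probability $1/\Lambda$, run the following test with fresh randomness.

1. A public fair coin decides whether to replace $(p,q)$ by $(1-p,1-q)$ within the test.
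2. A uniform $u\in[0,1]$ is sampled publicly.
3. The sender sends a bit with mean $a=(u-p)_+$.
4. The receiver announces a *click* exactly when this bit is 1 and $u<q$.

A test clicks with probability $\delta^2/4$. Tests do not affect the main messages or the values $p,q$. Let $\pi'$ be this protocol, stopped at click number $k=\lceil r/\Lambda\rceil$.

*Counting clicks.* Under $\mu_b$, the expected number of clicks is at most $r\gamma/(4\Lambda)\le k\gamma/4$. So $\pi'$ is stopped with probability at most $\gamma/4$. Take an event that is more likely under $\mu_b$ than under $\mu_{1-b}$ by $\gamma$, and intersect it with not being stopped. This shows $\gamma'\ge3\gamma/4$.

The number of clicks is a function of the transcript with values in $[0,k]$. Its mean under $\mu_{1-b}$ is therefore at most $k\gamma/4+k\gamma'$. Summing over the steps reached by $\pi'$, we obtain
$$\mathbb E_{\bar\mu}\sum\delta^2=4\Lambda\,\mathbb E_{\bar\mu}[\text{clicks}]=O(\Lambda k\gamma')=O(r\gamma'). \tag{3}$$

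*Information.* Apply (F2) under $\bar\mu$ with the following predictors.

- For a noisy bit, use $q$. The cost is $O(\delta^2)$.
- For an original bit, predict the majority with probability $1-1/N$. The expected cost is $O(\Lambda/N)$.
- For a click, use probability $1/N$. The expected cost per test is $O(\Lambda\delta^2+1/N)$.
- For the first bit of a test, use $a'=(u-q)_++1/N$.

We bound the last cost by integrating over $u$. For $u\le q+\delta$, the divergence is at most $a\Lambda+O(a')$. Both $a$ and $a'-1/N$ are at most $2\delta$ there, and both vanish for $u<q-\delta$. For $u>q+\delta$, the divergence is $O((\delta+1/N)^2/a')$, and $\int_q^1du/a'=O(\Lambda)$. So this cost is also $O(\Lambda\delta^2+1/N)$ per test.

Tests run with probability $1/\Lambda$. The total is therefore $O(\mathbb E_{\bar\mu}\sum\delta^2+t\Lambda/N)$. This is $O(r\gamma')$, by (3) and $r\gamma\ge1$. ∎

### 4.3 Completing the proof

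*Proof of Proposition 6.* Let $m_b(y)=\Pr_\mu[Y=y,\ g=b]$ and $\kappa=\sum_y|m_0-m_1|$. If $\kappa\ge d/(16n)$, Bob announces the likelier value given $y$. This has advantage $\kappa$ and information at most 1, which suffices because $\rho\ge n/d$.

Otherwise put $w=\min(m_0,m_1)$ and $Z=\sum_yw(y)=(1-\kappa)/2\ge1/4$. Consider the matched pair
$$\mu_b(x,y)=\frac{w(y)}Z\,\mu(x\mid y,\ g=b).$$
Lemmas 7 and 8, with $r=O(\rho)$, give $\pi'$ with $\gamma'\ge d/(4n)$ and $\mathrm{IC}_{\bar\mu}(\pi')=O(\rho\gamma')$.

Bob announces that he participates with probability $w(y)/\max_bm_b(y)$. If he does, the players run $\pi'$ and Bob announces the maximum-likelihood value of $b$. Otherwise they output a public random bit.

The participating part of $\mu$ is pointwise at most $2Z\bar\mu$. The missing mass is $\sum_yw(1-w/\max_bm_b)\le\kappa$. So the advantage is at least $2Z\gamma'-\kappa\ge\gamma'/4$.

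By concavity and nonnegativity of information cost, the information is at most $2+2Z\cdot\mathrm{IC}_{\bar\mu}(\pi')$. Since $\rho\gamma'\ge1/4$, the proposition follows. ∎

*Proof of Theorem 2.* Proposition 6 gives $L(g)\le K\rho$, which is (a).

For (b), put $\gamma_0=d/(16n)$ and $\rho_0=K\rho$. By Proposition 6 and (F3), a single protocol $\pi$ satisfies
$$\mathrm{IC}_\mu(\pi)+\rho_0\gamma_0/2\le2\rho_0\,\mathrm{adv}_\mu(\pi)\quad\text{for every }\mu. \tag{4}$$
Taking $\mu$ to be a point mass shows that its advantage on every input is at least $\beta=\gamma_0/4$.

Repeat $\pi$ until one answer leads by $k=\lceil4/\gamma_0\rceil$, with a large finite cap on the number of repetitions. The wrong answer wins with probability at most $\big(\frac{1-\beta}{1+\beta}\big)^k\le e^{-2}$. For a large enough cap, the total error is below $1/3$.

Fix any input distribution, and apply (4) to its conditional distribution before each repetition. The information cost of that repetition is at most $2\rho_0$ times the expected increase in the lead of the correct answer. This lead starts at 0 and never exceeds $k$. Hence $\mathrm{IC}(g)\le2\rho_0k=O(\rho n/d)$, which is (b). ∎

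### 4.4 Disjointness

**Proposition 9.** $L(\mathrm{DISJ}_k)=\Omega(k)$.

*Proof.* We adapt the small-advantage arguments of [13, 14]. Let $L'=2L(\mathrm{DISJ}_k)$. By (F3), some $\pi$ satisfies $\mathrm{IC}_\mu(\pi)+1\le L'\,\mathrm{adv}_\mu(\pi)$ for all $\mu$. In particular, it has positive advantage on every input.

Let $\sigma$ be uniform on $\{00,01,10\}$, let $\mu=\sigma^k$, and let $a=\mathrm{adv}_\mu(\pi)\ge1/L'$. Let $s=1$ if $\pi$ answers "disjoint", and $s=-1$ otherwise.

Let $\pi_j$ embed a pair of bits in coordinate $j$, sampling $X_{>j},Y_{<j}$ publicly and the remaining bits privately. The chain rule gives $\sum_j\mathrm{IC}_\sigma(\pi_j)\le\mathrm{IC}_\mu(\pi)\le L'a$, as in [3].

On input $uv$, a transcript of $\pi_j$ has probability of the form $P_{uv}=f_uh_v$. By the AM–GM inequality,
$$P_{10}+P_{01}-P_{00}-P_{11}\le(\sqrt{P_{10}}-\sqrt{P_{01}})^2.$$
The left side sums to zero over transcripts. The right side sums to $O(\mathrm{IC}_\sigma(\pi_j))$. This follows from the Hellinger triangle inequality through $P_{00}$, since Jensen–Shannon divergence bounds squared Hellinger distance. So the left side has $\ell_1$-norm $O(\mathrm{IC}_\sigma(\pi_j))$.

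Since $\mathbb E_{11}s\le0$, we get $\mathbb E_{10}s+\mathbb E_{01}s-\mathbb E_{00}s\le O(\mathrm{IC}_\sigma(\pi_j))$. Summing over $j$ gives
$$3\,\mathbb E_\mu[s\,(n_{10}+n_{01}-n_{00})]\le KL'a,$$
where $n_{uv}$ counts the coordinates equal to $uv$.

The quantity $n_{10}+n_{01}-n_{00}$ is at least $k/6$, except with probability $e^{-\Omega(k)}$. Also $\mathbb E[s\mid x,y]\in[0,1]$ on the support of $\mu$. Hence $ka/2-6ke^{-\Omega(k)}\le KL'a$. Divide by $a$ and use $1/a\le L'$. ∎

## 5. Proof of Theorem 3

The gadget encodes a gap-majority instance together with an algebraic proof that the gap promise holds. The proof is cheap to check, but does not help to tell which side of the gap the instance is on.

Algebraic proofs were recently used to make promise problems total by Gavinsky and by Wang and Wu [15]. In [15] the proof sits at a hidden address. Ours sits at a known location and is hidden by random masking.

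### 5.1 The gadget and its protocol

Choose the parameters as follows.

- Let $m_1=m$, $m_2=m+2$, $M=m_1m_2$ and $N=4M^2$.
- Let $P$ be a prime with $m+2<P<2m+4$.
- Let $\mathbb F$ be a field of characteristic $P$ and size $q\ge100N$, with $q\equiv1\pmod M$.
- Let $H,H_1,H_2\le\mathbb F^\times$ be the subgroups of orders $M,m_1,m_2$.

Since $m_1$ and $m_2$ are coprime, $H$ is a grid. Its *rows* are the cosets of $H_1$ and its *columns* are the cosets of $H_2$. A last parameter $D$ tends to infinity with all the others fixed, and $o(1)$ refers to this limit.

The inputs are $x,y\in\mathbb F^{3N\times D}$, encoded as bit strings by any surjection. Put $Z=xy^{\mathsf T}$. Each of the three diagonal $N\times N$ blocks $B$ of $Z$ defines a polynomial $\sum_{0\le i,j<N}B_{ij}s^{i+j}$. Call these polynomials $a_1,a_2,r$.

The input is *valid* if the following polynomial identities hold:
$$\sum_{\zeta\in H_1}a_1(\zeta s)=0,\qquad\sum_{\zeta\in H_2}a_2(\zeta s)=0,\qquad(a_1+a_2)^2-1=(s^M-1)\,r. \tag{5}$$

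For a valid input, the values $w_h=a_1(h)+a_2(h)$, for $h\in H$, are $\pm1$ and sum to zero in $\mathbb F$. Since $M$ is odd, their integer sum $\sigma$ is an odd multiple of $P$. Define the total function
$$g(x,y)=1\iff\text{the input is valid and }\sigma>0.$$

Evaluating one of the polynomials at a point is an inner product in $\mathbb F^D$, which costs $O(D\log q)$ bits. The protocol checks (5) at a random point and outputs 0 if a check fails. Otherwise it samples $m$ independent values $w_h$, and outputs 1 if most of them are $+1$. The total cost is $O(mD\log q)$.

An invalid input is rejected with probability at least $1-4N/q\geq0.96$. A valid input has $|\sigma|/M\ge1/m$, so the majority has advantage $\Omega(m^{-1/2})$.

It remains to prove that, for large $D$,
$$\mathrm{IC}(g)=\Omega(MD\log q). \tag{6}$$

### 5.2 The hard distributions

For $j=1,2$, let $\mathcal A_j$ be the space of polynomials of degree less than $M^2$ that satisfy the $j$-th identity of (5). Equivalently, no exponent divisible by $m_j$ occurs in them.

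Every $w\in\mathbb F^H$ with sum zero equals $(a_1+a_2)|_H$ for some $a_j\in\mathcal A_j$. Indeed, its interpolating polynomial has zero constant term, and no exponent strictly between $0$ and $M$ is divisible by both $m_1$ and $m_2$.

For $\sigma\in\{-P,P,3P\}$, define $\mu^\sigma$ by four successive uniform choices:

1. Choose $w\in\{\pm1\}^H$ with integer sum $\sigma$.
2. Choose $(a_1,a_2)\in\mathcal A_1\times\mathcal A_2$ consistent with $w$. This determines $r$, of degree less than $2M^2$.
3. Choose $Z$ consistent with $(a_1,a_2,r)$.
4. Choose $(x,y)$ with $xy^{\mathsf T}=Z$.

Fix a nontrivial additive character $\chi$ of $\mathbb F$. The characters of $Z$ are $\chi(\langle\Gamma,Z\rangle)$, indexed by matrices $\Gamma$. For subspaces $U,V\le\mathbb F^{3N}$, put
$$\mathcal S_{U,V}=U\otimes\mathbb F^{3N}+\mathbb F^{3N}\otimes V.$$

**Lemma 10.** Let $k=\dim U+\dim V\le M/100$. If $\varphi(Z)$ has Fourier support in $\mathcal S_{U,V}$, then $\mathbb E[\varphi(Z)\mid w]$ depends on at most $9k$ coordinates of $w$.

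*Proof.* We first show that $\varphi$ sees the polynomials only modulo a polynomial of degree $O(k)$. We then show that these residues reveal few coordinates of $w$.

*Reduction to residues.* Averaging over $Z$ given $(a_1,a_2,r)$ retains only the characters whose matrices are block diagonal with Hankel blocks. All matrices in $\mathcal S_{U,V}$ have rank at most $k$.

For each block, the retained matrices in $\mathcal S_{U,V}$ therefore give a linear space $\mathcal L$ of functionals on polynomials. For every $\lambda\in\mathcal L$, the form $(\psi,\psi')\mapsto\lambda(\psi\psi')$, on polynomials of degree less than $N$, has rank at most $k$.

Restrict these forms to degree less than $N/2$. Let $\lambda_0$ maximize the restricted rank, and let $\mathcal K$ be its restricted kernel. We claim that
$$\lambda(\psi\psi')=0\qquad\text{for all }\lambda\in\mathcal L\text{ and }\psi,\psi'\in\mathcal K. \tag{7}$$
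Take the matrix of $\lambda_0+t\lambda$ on a complement of $\mathcal K$, bordered by row $\psi$ and column $\psi'$. By maximality of the rank, its determinant vanishes for every $t\in\mathbb F$. The determinant has degree at most $k+1<q$ in $t$, so it is the zero polynomial. Its linear coefficient is a nonzero multiple of $\lambda(\psi\psi')$, which proves (7).

The kernel of the unrestricted form of $\lambda_0$ contains a nonzero polynomial $e$ of degree at most $k$. Then $e\psi\in\mathcal K$ whenever $\deg\psi<N/2-k$. By (7), every $\lambda\in\mathcal L$ vanishes on all multiples of $e^2$ of degree less than $2M^2$.

Let $E$ be the product of the three polynomials $e$, one for each block, so $\deg E\le3k$. The conditional average of $\varphi$ depends only on $(a_1,a_2,r)\bmod E^2$. Since $s^M-1$ is squarefree, (5) shows that this is determined by $(a_1,a_2)\bmod E^4$.

*What the residues reveal.* Let $R$ be the set of roots of $E$ in $H$. Suppose $h,h'\notin R$ lie in the same row. We construct $a_1\in\mathcal A_1$, divisible by $E^4$, with $a_1|_H=\mathbf 1_h-\mathbf 1_{h'}$.

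The polynomial
$$\hat E(s)=(s^M-1)\prod_{\zeta\in H_1}E(\zeta s)^4$$
has degree at most $M^2$ and is invariant under $s\mapsto\zeta s$ for $\zeta\in H_1$. For $h\in H$, let $\iota_h$ be the polynomial of degree less than $\deg\hat E$ that is $1$ modulo the full power of $s-h$ in $\hat E$, and $0$ modulo the complementary factor.

By uniqueness, $\iota_h(\zeta s)=\iota_{h/\zeta}(s)$. Hence $a_1=\iota_h-\iota_{h'}$ lies in $\mathcal A_1$. It has the required values on $H$, and it is divisible by $E^4$ because $h,h'\notin R$. The same construction works for columns, using $\mathcal A_2$.

Let $J$ consist of $R$ together with all rows at least half of whose points lie in $R$. Then $|J|\le3|R|\le9k$. Any two remaining rows share a column in which both of their entries avoid $R$.

It follows that every zero-sum vector supported outside $J$ equals $(a_1+a_2)|_H$ for some $a_j\in\mathcal A_j$ divisible by $E^4$. Translating by such a pair shows that the law of $(a_1,a_2)\bmod E^4$ given $w$ depends only on $w_J$. ∎

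We compare three distributions, as in the Gap-Hamming lower bound [16].

**Lemma 11.** There is an absolute constant $\varepsilon_0>0$ such that the following holds for large $m$. If $\Psi(w)$ is a sum of nonnegative functions, each depending on at most $\varepsilon_0M$ coordinates, then
$$\mathbb E_{\mu^P}\Psi\le1.01\sqrt{\mathbb E_{\mu^{-P}}\Psi\cdot\mathbb E_{\mu^{3P}}\Psi}.$$

*Proof.* By Cauchy–Schwarz, it suffices to treat the indicator of a pattern with $u$ plus signs and $v$ minus signs. Its probability is $p_\sigma=(n_+)_u(n_-)_v/(M)_{u+v}$, where $n_\pm=(M\pm\sigma)/2$ and $(\cdot)_u$ is a falling factorial.

So $p_P^2/(p_{-P}\,p_{3P})$ is a product of $u+v$ factors $(1-P^2/j^2)^{-1}$, each with $j\ge M/4$. Since $P^2=O(M)$, this product is $e^{O(\varepsilon_0)}$. ∎

### 5.3 The information lower bound

Suppose $\pi$ computes $g$ with error at most $1/3$, and that $I:=\mathrm{IC}_{\mu^P}(\pi)\le c_0MD\log q$ for a small absolute constant $c_0$. We derive a contradiction for large $D$.

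Write the probability of a transcript $\ell$ as $c_\ell f_\ell(x)h_\ell(y)$, where $f_\ell$ and $h_\ell$ have uniform mean 1. Then $\sum_\ell c_\ell=1$.

Let $Q=q^{9N^2}$ be the number of matrices $Z$. Under uniform inputs, every nontrivial character of $Z$ has mean at most $q^{-D}$. So $Z$ has density $1+o(1)$, and $\mu^P$ has density at most $2Q$, relative to the respective uniform distributions.

*Truncation.* Under $\mu^P$, the random variable
$$\log\frac{f_\ell(X)}{\mathbb E_{\mu^P}[f_\ell(X)\mid Y]}$$
has mean $I(\Pi;X\mid Y)\le I$. It is a log-likelihood ratio, so its negative part has mean at most 1.

The denominator is at most $2000Q$ unless the marginal density of $Y$ is below $10^{-3}$. That event has probability at most $10^{-3}$. By Markov's inequality, $f_\ell(X)\le2^t$ except with probability $0.002$, where
$$t=1000(I+1)+\log(2000Q).$$
Set $f_\ell$ to zero wherever it exceeds $2^t$, and do the same for $h_\ell$.

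*Partition.* We use a subspace version of the density-restoring partition [17]. Put $\xi=1/(2000Q)$. While the remaining part of $f_\ell$ has uniform mean at least $\xi$, repeat the following step.

Let $x$ be distributed proportionally to the remaining part. Choose a maximal subspace $U$ such that some value of $(u^{\mathsf T}x)_{u\in U}$ has probability at least $q^{-0.9D\dim U}$. The zero subspace always qualifies. Remove the part having that value, and call it a *piece*.

A piece has uniform mean at least $\xi q^{-0.9D\dim U}$ and at most $2^tq^{-D\dim U}$. Therefore
$$\dim U\le\frac{10(t+\log(1/\xi))}{D\log q}\le10^4c_0M+o(1). \tag{8}$$
By maximality, if $u_1,\dots,u_j$ are independent modulo $U$, then each value of $(u_1^{\mathsf T}x,\dots,u_j^{\mathsf T}x)$ has probability at most $q^{-0.9Dj}$ within the piece.

Partition $h_\ell$ in the same way, with subspaces $V$. Over all transcripts, the leftovers have $\mu^P$-probability at most $2Q\xi=0.001$ on each side. In total we have discarded probability at most $0.006$.

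*Pairs of pieces.* For pieces $f'$ of $f_\ell$ and $h'$ of $h_\ell$, let $\omega=c_\ell\,\mathbb Ef'\,\mathbb Eh'$, with uniform means. These weights sum to at most 1. Let $\varphi$ be the density of $Z$ when $x$ and $y$ are drawn independently, proportionally to $f'$ and $h'$.

Any $\Gamma\notin\mathcal S_{U,V}$ can be written as $\Gamma_0+\sum_{i=1}^ju_i\otimes v_i$. Here $\Gamma_0\in\mathcal S_{U,V}$, $j\ge1$, the $u_i$ are independent modulo $U$, and the $v_i$ are independent modulo $V$.

On this pair of pieces, $\langle\Gamma_0,Z\rangle$ is a function of $x$ plus a function of $y$. The remaining term is an inner product in $\mathbb F^{Dj}$, whose character matrix has operator norm $q^{Dj/2}$. Hence
$$|\mathbb E\,\chi(\langle\Gamma,Z\rangle)|\le q^{Dj/2}\cdot q^{-0.45Dj}\cdot q^{-0.45Dj}\le q^{-0.4D}.$$

Let $\tilde\varphi$ be the average of $\varphi$ over cosets of $\mathcal S_{U,V}^\perp$. It is nonnegative, has Fourier support in $\mathcal S_{U,V}$, and satisfies $\|\varphi-\tilde\varphi\|_\infty\le Qq^{-0.4D}$.

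When $(x,y)$ is uniform given $Z$, this pair of pieces therefore has probability $\omega(\tilde\varphi(Z)+o(1))$. The error term is uniform over all pairs and all $Z$.

*Contradiction.* Sum over the pairs of pieces of all accepting transcripts:
$$\Psi(w)=\sum\omega\;\mathbb E[\tilde\varphi(Z)\mid w].$$
For small $c_0$, (8) and Lemma 10 show that Lemma 11 applies to $\Psi$. On the other hand, correctness of $\pi$ gives
$$\mathbb E_{\mu^P}\Psi\ge0.66-o(1),\qquad\mathbb E_{\mu^{-P}}\Psi\le\tfrac13+o(1),\qquad\mathbb E_{\mu^{3P}}\Psi\le1+o(1).$$
Since $1.01/\sqrt3<0.59$, this is a contradiction. This proves (6), and with it the first assertion of Theorem 3.

### 5.4 The outer problem

Let $\gamma=\Theta(m^{-1/2})$ be a lower bound on the advantage of the protocol in Section 5.1. As in [6], let $S$ ask for a string that agrees with $z$ in at least $(\frac12+\frac\gamma4)n$ positions.

Running that protocol independently on all $n$ coordinates costs $O(n\cdot\mathrm{IC}(g)/m)$. By Hoeffding's inequality, it solves $S\circ g^n$ with probability $1-e^{-\Omega(\gamma^2n)}$.

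Querying $\lceil\gamma n\rceil$ bits and guessing the rest also solves $S$ with probability $1-e^{-\Omega(\gamma^2n)}$. Conversely, on a uniform $z$, the unqueried bits remain independent and uniform at every leaf. So a tree making at most $\gamma n/8$ queries succeeds with probability $e^{-\Omega(\gamma^2n)}$.

Both bounds in Theorem 3 follow once $n\ge c_{\varepsilon,\varepsilon'}m$. Taking $D$ large ensures $\mathrm{IC}(g)\ge c\log n$ for any prescribed $c$, so the conjecture is false. ∎

## References

1. A. Chattopadhyay, Y. Filmus, S. Koroth, O. Meir, T. Pitassi. Query-to-communication lifting using low-discrepancy gadgets. arXiv:1904.13056.
2. Y. Manor, O. Meir. Lifting with inner functions of polynomial discrepancy. RANDOM 2022; arXiv:2404.07606.
3. B. Barak, M. Braverman, X. Chen, A. Rao. How to compress interactive communication. STOC 2010.
4. P. Sawettamalya, H. Yu. Gap-majority lemmas in communication complexity. arXiv:2607.07396.
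5. P. Sawettamalya. Weak composition theorems for randomized communication. arXiv:2611.16192.
6. D. Gavinsky, T. Lee, M. Santha, S. Sanyal. A composition theorem for randomized query complexity via max conflict complexity. arXiv:1811.10752; see also arXiv:1801.02226.
7. Y. Li. A note on the tight example in "On the randomised query complexity of composition". arXiv:1809.01118.
8. A. Sherstov. Communication complexity under product and nonproduct distributions. CCC 2008.
9. S. Ben-David, E. Blais, M. Göös, G. Maystre. Randomised composition and small-bias minimax. FOCS 2022.
10. G. Pisier. Grothendieck's theorem, past and present. Bull. Amer. Math. Soc., 2012.
11. M. Braverman, O. Weinstein. An interactive information odometer and applications. STOC 2015.
12. M. Göös, T. S. Jayram, T. Pitassi, T. Watson. Randomized communication vs. partition number. ICALP 2017.
13. M. Braverman, A. Moitra. An information complexity approach to extended formulations. STOC 2013.
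14. M. Göös, T. Watson. Communication complexity of set-disjointness for all probabilities. Theory of Computing, 2016.
15. H. Wang, P. Wu. Efficient randomized communication without large monochromatic rectangles. arXiv:2609.20763. See also D. Gavinsky, arXiv:2608.18784.
16. A. Chakrabarti, O. Regev. An optimal lower bound on the communication complexity of Gap-Hamming-Distance. STOC 2011.
17. M. Göös, T. Pitassi, T. Watson. Query-to-communication lifting for BPP. FOCS 2017.
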